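\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notations}[theorem]{Notations}
\def\bE{\mathbb E}\def\bP{\mathbb P}
\def\fE{\mathbf E}\def\fP{\mathbf P}
\def\sE{\mathsf E}\def\sP{\mathsf P}
\def\mE{\mathscr E}\def\cA{\mathcal A}
\def\1{\mathbf 1}\def\e{\varepsilon}\def\om{\omega}
\def\dd{\mathrm d}\def\bK{\overline K}

\begin{document}

\title[A sharp Harris criterion with infinite variance]
{On a sharp Harris criterion for pinning and directed polymer models with infinite variance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the directed polymer on $\mathbb Z^d$ and the disordered pinning model with i.i.d.\ weights $1+\beta\om$, assuming only that $\om\ge-1$ and $\bE[\om]=0$. We determine for which laws of $\om$ a small amount of disorder is irrelevant.

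In dimension $d\ge3$, the polymer has a weak disorder phase if and only if $\bE[\om_+^{1+2/d}\log_+\om]<\infty$. For pinning with inter-arrival law $K(n)\asymp n^{-1-\alpha}$ and $\alpha<\frac12$, disorder is irrelevant if and only if $\bE[\om_+^{p}\log_+\om]<\infty$, where $p=1/(1-\alpha)$. We also treat slowly varying corrections to $K$. When $\om$ has the marginal tail $x^{-p}$, we prove that the critical point is shifted by $\exp\{-(C+o(1))\beta^{-p/2}\}$ and compute $C$. The proofs view the partition function as the density of a randomized shift and estimate the self-energy of that shift in place of a second moment.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns two disordered systems built from independent copies of a weight
\begin{equation}\label{e:Y}
Y=1+\beta\om,\qquad\text{where }\ \om\ge-1,\quad \bE[\om]=0,\quad \beta\in(0,1).
\end{equation}
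No further moment of $\om$ is assumed. The first system is the \emph{directed polymer}, with partition function
\[
W_N=\fE\Big[\prod_{n=1}^NY_{n,X_n}\Big],
\]
where $X$ is the simple random walk on $\mathbb Z^d$. \emph{Weak disorder} holds if the martingale $W_N$ has a positive limit, and \emph{very strong disorder} holds if it decays exponentially.

The second system is the \emph{pinning model}. Let $\tau=\{0=\tau_0<\tau_1<\cdots\}$ be a recurrent renewal process with
\begin{equation}\label{e:K}
K(n):=\fP(\tau_1=n)=L(n)\,n^{-1-\alpha},\qquad \alpha\in(0,\tfrac12),
\end{equation}
where $L>0$ is slowly varying. Write $u(n)=\fP(n\in\tau)$, and set
\[
Z_{N,h}=\fE\Big[\1_{\{N\in\tau\}}\prod_{n\in\tau\cap(0,N]}e^hY_n\Big],\qquad
F(\beta,h)=\lim_{N\to\infty}\frac{\bE[\log Z_{N,h}]}N=\sup_N\frac{\bE[\log Z_{N,h}]}N .
\]
The last equality is superadditivity. The critical point $h_c(\beta)=\inf\{h:F(\beta,h)>0\}$ is nonnegative. Disorder is \emph{relevant} if $h_c(\beta)>0$ for every $\beta$, and \emph{irrelevant} if $h_c(\beta)=0$ for all small $\beta$.

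For which laws of $\om$ is a small amount of disorder irrelevant? The answer is known when $\om$ has finite variance or a pure power tail (see Section~\ref{sec:harris}). We answer the question for an arbitrary law.

\subsection{Main results and literature review}
Throughout, we put
\[
p=1+\frac2d\ \text{ for the polymer},\qquad p=\frac1{1-\alpha}\ \text{ for pinning},\qquad \theta=p-1 .
\]

\begin{theorem}\label{thm:polymer}
For the directed polymer in dimension $d\ge3$, the following dichotomy holds.
\begin{enumerate}
\item If $\bE[\om_+^{p}\log_+\om]<\infty$, then for all small $\beta$ the martingale $W_N$ converges in $L^p$ to an almost surely positive limit.
\item If $\bE[\om_+^{p}\log_+\om]=\infty$, then for every $\beta$ we have $\limsup_N\frac1N\log W_N<0$ almost surely.
\end{enumerate}
\end{theorem}
\begin{proof}
See Proposition~\ref{prop:irr} for (1) and Proposition~\ref{prop:rel-pol} for (2).
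\end{proof}

For pinning, the logarithm is replaced by the function
\[
M(x)=\sum_{n\ge0}u(n)^p\,\1_{\{xu(n)\ge1\}} .
\]

\begin{theorem}\label{thm:pinning}
Consider the pinning model \eqref{e:K}.
\begin{enumerate}
\item Suppose that $\sup_{x\ge1}M(x^2)/M(x)<\infty$. If $\bE[\om_+^pM(\om)]<\infty$, then for all small $\beta$ we have $h_c(\beta)=0$ and $F(\beta,h)=h^{1/\alpha+o(1)}$ as $h\downarrow0$.
\item If $\bE[\om_+^pM(\om)]=\infty$, then $h_c(\beta)>0$ for every $\beta$.
\end{enumerate}
\end{theorem}
\begin{proof}
See Proposition~\ref{prop:irr} for (1) and Proposition~\ref{prop:rel-pin} for (2).
\end{proof}

\begin{remark}\label{rem:examples}
The regularity assumption in (1) involves only the renewal process. It holds whenever $\sum_nu(n)^p<\infty$. It also holds if $L(n)\asymp(\log n)^b$ for some $b\in\mathbb R$. In that case, by Lemma~\ref{lem:renewal}, $M(x)$ is of order $(\log x)^{1-bp}$, $\log\log x$ or $1$, according as $bp<1$, $bp=1$ or $bp>1$. In particular, for $L\asymp1$, disorder is irrelevant if and only if $\bE[\om_+^p\log_+\om]<\infty$.
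\end{remark}

The third result gives the size of the shift in the marginal stable case.

\begin{theorem}\label{thm:shift}
Assume that $L(n)\to c_K\in(0,\infty)$ and $\bP(\om>x)\sim c_\om x^{-p}$ with $c_\om\in(0,\infty)$. Put $c_u=\alpha\sin(\pi\alpha)/(\pi c_K)$. Then
\[
\lim_{\beta\downarrow0}\beta^{p/2}\log h_c(\beta)=-\frac{\alpha\pi}{\sqrt{2c_\om c_u^{\,p}}}.
\]
\end{theorem}
\begin{proof}
Combine Propositions~\ref{prop:upper} and~\ref{prop:lower} with \eqref{e:R}.
\end{proof}

Our starting point is the method by which Li, Song, Wei and Zhang \cite{LSWZ} solve a stochastic heat equation arising from pinning in a correlated Gaussian environment. Following \cite{QRV,Sha16}, they read the partition function as the density of the noise after a \emph{randomized shift}. They then deduce uniform integrability from the almost sure finiteness of the \emph{self-energy} of the shift, in a regime where the second moment is infinite.

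Here the second moment fails for another reason, namely the tail of $\om$. The shift becomes size-biasing of the weights along a random path, as in Birkner's criterion \cite{Bir04}. The self-energy becomes a sum over the finite subsets of that path. This sum has infinite mean when $\bE[\om^2]=\infty$. We control it by grouping subsets according to their heaviest part, which reduces the problem to counting clusters of large weights. When such clusters are scarce, the self-energy is tight. When they are plentiful, they reveal the shift, and disorder is relevant. The factor $\log_+\om$ and the exponent $p/2$ both come from clusters.

\begin{notations}
We write $\bP,\bE$ for the environment and $\fP,\fE$ for the path. For the renewal process, $\fP_N=\fP(\,\cdot\,|\,N\in\tau)$, $H_N=|\tau\cap(0,N]|$, $\bK(x)=\fP(\tau_1>x)$ and $U(r)=\sum_{n=1}^ru(n)$. The positive constants $c,C$ may change from one occurrence to the next.
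\end{notations}

\subsection{The Harris criterion and heavy tails}\label{sec:harris}
With finite variance, the polymer has a weak disorder phase when $d\ge3$ \cite{IS88,Bol89}. Very strong disorder holds for every $\beta$ when $d\le2$ \cite{CV06,Lac10a}. For pinning with light tails, the prediction of Harris \cite{Har74} was brought to its final form by Berger and Lacoin \cite{BL18}: disorder is relevant if and only if $\sum_nu(n)^2=\infty$. They also found the sharp asymptotics of $\log h_c(\beta)$, which is of order $-\beta^{-2}$ when $\alpha=\frac12$ and $L$ is constant.

The closest earlier results assume $\bP(\om>x)\sim c_\om x^{-\gamma}$ with $\gamma\in(1,2)$. Viveros \cite{Viv21} proved that the polymer has a weak disorder phase if and only if $\gamma>1+2/d$. Lacoin and Sohier \cite{LS17} proved that pinning disorder is irrelevant for $\gamma>p$ and relevant for $\gamma<p$. For the marginal case they proposed $\sum_nu(n)^\gamma=\infty$ as the criterion for relevance. Lacoin \cite{Lac19} treated $\gamma=p$ with $L$ asymptotically constant. He proved $h_c(\beta)\ge\exp(-C\beta^{-2p})$, suggested that $2p$ could be lowered to $p$, and left the true order open.\footnote{The conjecture of \cite{LS17}, and the bound and comment of \cite{Lac19}, are quoted from memory. No proof below uses them.} Subcritical systems with heavy tails have recently been studied by Gomez \cite{Gom26}.

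Junk and Lacoin \cite{JL24,JL25} proved that strong and very strong disorder coincide for the polymer. The exponent $1+2/d$ is central to their work. We borrow from them the idea of detecting a size-biased path through one rare favourable pattern.

\subsection{Discussion on some other models}
On a tree, a weak disorder phase exists exactly when $\bE[\om_+\log_+\om]<\infty$ \cite{KP76}. Theorem~\ref{thm:polymer} is the lattice version of this Kesten--Stigum condition.

For the stochastic heat equation with L\'evy noise, Berger, Chong and Lacoin \cite{BCL23} showed that $\int_0^1z^{1+2/d}|\log z|\,\lambda(\dd z)<\infty$ is a sufficient small-jump condition for existence when $d\ge2$. Despite the resemblance, this is a question about short scales. That equation has no weak disorder phase in any dimension \cite{BCL23}.

Our clusters turn out to obey the coalescence equation of Derrida and Retaux \cite{DR14}, see also \cite{CDDS20}. The explicit solution used in Lemma~\ref{lem:DR} is theirs. Its blow-up time gives the constant in Theorem~\ref{thm:shift}.

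\subsection{Contributions and discussions}
The results improve on earlier work in three ways.
\begin{enumerate}
\item Theorems~\ref{thm:polymer} and~\ref{thm:pinning} give necessary and sufficient conditions with no regularity assumption on the law of $\om$. They show that a finite moment of the critical order $p$ is in general not enough for irrelevance.
\item The criterion $\sum_nu(n)^\gamma=\infty$ is false. If $\gamma=p$, then $\bE[\om_+^p]=\infty$, so disorder is relevant for \emph{every} $L$ by Theorem~\ref{thm:pinning}(2). Yet $\sum_nu(n)^p<\infty$ when $L(n)\sim c(\log n)^b$ with $b>1-\alpha$.
\item Theorem~\ref{thm:shift} gives matching bounds on the marginal shift, with the constant. The exponent is $p/2$, and not the value $p$ suggested by the finite variance theory.
\end{enumerate}
Two questions are not settled here. We have no exact criterion for those irregular $L$ which violate the assumption in Theorem~\ref{thm:pinning}(1). We also do not prove the analogue of Theorem~\ref{thm:shift} for the free energy of the polymer.

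\subsection{Organization of the paper}
Section~\ref{sec:pre} introduces the self-energy, the clusters and two finite-volume criteria. Irrelevance is proved in Section~\ref{sec:irr}, relevance in Section~\ref{sec:rel}, and Theorem~\ref{thm:shift} in Section~\ref{sec:shift}. Appendix~\ref{sec:app} contains standard renewal estimates.

\section{Preliminaries}\label{sec:pre}

\subsection{Randomized shift and self-energy}
Let $\sP$ be the following joint law of the path and the environment. The path has law $\fP$. Given the path, the variables $\om$ are independent, with law $Y\dd\bP$ at the visited sites and law $\bP$ elsewhere. Define $\sP_N$ in the same way from $\fP_N$, and let
\[
\hat Z_N=\fE_N\Big[\prod_{n\in\tau\cap(0,N)}Y_n\Big].
\]
By Fubini's theorem,
\begin{equation}\label{e:shift}
\bE[W_Nf(\om)]=\sE[f(\om)],\qquad \bE[\hat Z_Nf(\om)]=\sE_N[f(\om)],
\end{equation}
for $f\ge0$ depending on the environment up to time $N$, respectively $N-1$. Thus each partition function is the density of a randomized shift.

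We treat the two models together by the following convention.
\begin{itemize}
\item For pinning, $v=u$ and $\zeta_n=\beta(\om_n)_+$.
\item For the polymer, $\tau=\{0,1,2,\dots\}$, $u\equiv1$, $v(n)=n^{-d/2}$ and $\zeta_n=C_d\beta(\om_{n,X_n})_+$. Here $C_d$ is such that $\fP(X_n=x)\le C_dv(n)$ for all $n\ge1$ and all $x$.
\end{itemize}
In both cases $\theta\in(0,1)$ and $0<v\le1$. There is also a constant $D\ge1$ such that
\begin{equation}\label{e:D}
v(n')\ge v(n)/D\qquad\text{for }1\le n\le n'\le2n .
\end{equation}
The moment conditions of Theorems~\ref{thm:polymer} and~\ref{thm:pinning} are both equivalent to
\begin{equation}\label{e:crit}
\sum_{n\ge1}u(n)v(n)^\theta\,\bE\big[\om^p;\ \om v(n)\ge1\big]<\infty .
\end{equation}

\begin{definition}[Self-energy]
A set $S\subset(0,N)$ of $k$ integers cuts $[0,N]$ into gaps of lengths $t_0,\dots,t_k$. The \emph{weight} of $S$ and the \emph{self-energy} are
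\[
w_N(S)=\frac{v(t_0)\cdots v(t_k)}{v(N)}\prod_{n\in S}\zeta_n,\qquad
\mE_N=\sum_{S\subset\tau\cap(0,N)}w_N(S).
\]
\end{definition}

\begin{lemma}\label{lem:energy}
For $\varrho\in(0,1]$, we have $\bE[\hat Z_N^{1+\varrho}]\le\sE_N[\mE_N^\varrho]$ and $\bE[W_{N-1}^{1+\varrho}]\le\sE_N[\mE_N^\varrho]$.
\end{lemma}
\begin{proof}
By \eqref{e:shift}, $\bE[\hat Z_N^{1+\varrho}]=\sE_N[\hat Z_N^\varrho]$. Condition on $\tau$ and on the weights along it. With $\tau'$ an independent copy of $\tau$, the conditional mean of $\hat Z_N$ is
\[
\fE_N'\Big[\prod_{n\in\tau\cap\tau'\cap(0,N)}Y_n\Big]\le\sum_{S\subset\tau\cap(0,N)}\fP'_N(S\subset\tau')\prod_{n\in S}\zeta_n=\mE_N .
\]
Jensen's inequality gives the claim. For the polymer, the same expansion gives the bound $\sum_Sv(t_0)\cdots v(t_{k-1})\prod_{n\in S}\zeta_n$. This is at most $\mE_N$, since $v(t_k)\ge v(N)$.
\end{proof}

\subsection{Tight blocks}
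We describe clusters on a logarithmic scale. A \emph{block} of size $k$ consists of \emph{marks} $a_1,\dots,a_k\in\mathbb R$ and \emph{links} $\ell_1,\dots,\ell_{k-1}\ge0$, where $\ell_i$ lies between $a_i$ and $a_{i+1}$. For a nonempty set $J=\{j_1<\dots<j_n\}\subset\{1,\dots,k\}$, put
\[
x(J)=\sum_{j\in J}a_j-\sum_{e=1}^{n-1}\max\{\ell_i:\ j_e\le i<j_{e+1}\}.
\]
The \emph{gain} of the block is $x=x(\{1,\dots,k\})=\sum_i a_i-\sum_i\ell_i$. The block is \emph{tight} if $x\ge x(J)$ for every nonempty $J$.

Choose one maximal link between each two consecutive elements of $J$. Call the other $k-|J|$ links of the block \emph{free}. Then
\begin{equation}\label{e:free}
x-x(J)=\sum_{i\notin J}a_i-\sum_{i\text{ free}}\ell_i .
\end{equation}

\begin{lemma}\label{lem:split}
\begin{enumerate}
\item Let $k\ge2$. Cut a block at a maximal link $\ell$ into two blocks with gains $x'$ and $x''$, so that $x=x'+x''-\ell$. The block is tight if and only if both parts are tight and $x',x''\ge\ell$. In particular, all marks and links of a tight block of size $k\ge2$ lie in $[0,x]$.
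\item Let $(a,\ell)$ be tight. If $\tilde\ell_i\le\ell_i+t$ and $\tilde a_i\ge a_i+t+t'$ for all $i$, then the block $(\tilde a,\tilde\ell)$ satisfies $\tilde x-\tilde x(J)\ge(k-|J|)t'$ for every nonempty $J$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $J$ meets the two parts in nonempty sets $J'$ and $J''$, then $x(J)=x(J')+x(J'')-\ell$. Taking one of $J',J''$ to be a full part shows that the other part must be tight. Taking $J$ equal to one part shows that the gain of the other must be at least $\ell$. Conversely, these conditions give $x\ge x(J)$ when $J$ meets both parts, and $x\ge\max(x',x'')\ge x(J)$ otherwise. The last assertion follows by induction.

(2) Keep the free links of $(a,\ell)$. Evaluated at $(\tilde a,\tilde\ell)$, the right-hand side of \eqref{e:free} is then a lower bound for $\tilde x-\tilde x(J)$, and it has increased by at least $(k-|J|)t'$.
\end{proof}

Consider Lebesgue measure on the tight blocks in $(0,\infty)^{2k-1}$ whose links are at most $s$. For $x\ge s$, let $g_k(s,x)$ be the density of the gain at $x$. By Lemma~\ref{lem:split}, the density with no restriction on the links is $g_k(x,x)$.

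\begin{lemma}\label{lem:DR}
For $0\le s\le x$ and $\mu>0$ with $\mu s<\pi/2$,
\begin{equation}\label{e:DR}
\sum_{k\ge1}(2\mu^2)^{k-1}g_k(s,x)=\frac{\exp\{2\mu(x-s)\tan(\mu s)\}}{\cos^2(\mu s)} .
\end{equation}
Moreover, $g_k(x,x)\ge(2x^2/\pi^2)^{k-1}$.
\end{lemma}
\begin{proof}
We have $g_1=1$. For $k\ge2$, Lemma~\ref{lem:split}(1) gives
\[
g_k(s,x)=\sum_{j=1}^{k-1}\int_0^s\dd\ell\int_\ell^xg_j(\ell,y)\,g_{k-j}(\ell,x+\ell-y)\,\dd y .
\]
Let $g(s,x)$ be the right-hand side of \eqref{e:DR}. Then $g(0,x)=1$, and differentiation shows that
\[
\partial_sg(s,x)=\frac{2\mu^2(x-s)}{\cos^2(\mu s)}\,g(s,x)=2\mu^2\int_s^xg(s,y)\,g(s,x+s-y)\,\dd y .
\]
The function $g$ is analytic in $2\mu^2$ for $|\mu|s<\pi/2$, and its Taylor coefficients obey the same recursion as $g_k$. This proves \eqref{e:DR}.

Next, $\cos^{-2}y=\sum_{n\ge1\text{ odd}}[(n\pi/2-y)^{-2}+(n\pi/2+y)^{-2}]$. The term $n=1$ shows that the coefficient of $y^{2k-2}$ is at least $2(2k-1)(2/\pi)^{2k}$, which exceeds $(2/\pi)^{2k-2}$ for $k\ge2$. Taking $s=x$ in \eqref{e:DR} gives the lower bound.
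\end{proof}

\subsection{Finite-volume criteria for pinning}
The first lemma is a version of Lacoin's martingale argument \cite{Lac10b}.

\begin{lemma}\label{lem:loc}
Fix $\varrho>0$ and $\e\in(0,\alpha)$. There is $N_0$ with the following property. If $\beta\le\frac12$, $N\ge N_0$ and $\bE[\hat Z_N^{1+\varrho}]\le3$, then $F(\beta,h)\ge1/N$ for all $h\ge N^{-\alpha+\e}$.
\end{lemma}
\begin{proof}
Let $Z'$ be the contribution to $\hat Z_N$ of the paths with $H_N\ge N^{\alpha-\e/2}$. By Lemma~\ref{lem:renewal}(4), $\bE[Z']\ge\frac12$ for large $N$. H\"older's inequality then gives $\bP(Z'\ge\frac14)\ge c$. We have $Z_{N,h}\ge K(N)/2$ and $Z_{N,h}\ge\frac12u(N)\exp(hN^{\alpha-\e/2})Z'$. Since $u\ge K$, for large $N$ we get
\[
\bE[\log Z_{N,h}]\ge\log(K(N)/8)+cN^{\e/2}\ge1.\qedhere
\]
\end{proof}

The second lemma turns a pattern that reveals the shift into a lower bound on $h_c$. Its Step~2 is the fractional moment method of \cite{DGLT09}. If $G$ is an event determined by $\om_1,\dots,\om_r$, we say that $G$ \emph{occurs at} $i$ when $(\om_{i+1},\dots,\om_{i+r})\in G$.

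\begin{lemma}\label{lem:deloc}
There is a constant $\Lambda$, depending only on $K(\cdot)$, with the following property. Suppose that $\bP(G)\le P_0\le1/\Lambda$ and
\begin{equation}\label{e:pattern}
\sP(G\text{ occurs at some }0\le i<r)\ge\Lambda\log(1/P_0)\,U(r)\,\bK(1/P_0).
\end{equation}
Then $h_c(\beta)\ge\bK(1/P_0)/\Lambda$.
\end{lemma}
\begin{proof}
We choose a large integer $b$, then a large $B$, and then a large $\Lambda$. The constants $c,C$ depend on none of them. Put $N=\lfloor1/(eP_0)\rfloor$ and $n=\lceil B\log N\rceil$.

\emph{Step 1: a test.} Let $\cA$ be the event that $G$ occurs in $n$ disjoint windows contained in $[1,N]$. By independence, $\bP(\cA)\le(NP_0)^n\le N^{-B}$. We claim that $\sP(\cA^c)\le1/B$.

Let $\sigma_0=0$, and let $\sigma_{j+1}$ be the first point of $\tau$ in $[\sigma_j+2r,\infty)$. Trial $j$ succeeds if $G$ occurs at some $i\in[\sigma_j,\sigma_j+r)$. Under $\sP$ the trials are i.i.d., and they use disjoint windows. By Markov's inequality and Wald's identity,
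\[
\fP(\sigma_j>N)\le\frac jN\,\fE[\sigma_1\wedge N]\le\frac jN\,\fE[\tau_1\wedge N]\sum_{i<2r}u(i)\le CjU(r)\bK(N).
\]
This is at most $1/(2B)$ for $j=\lfloor c/(BU(r)\bK(N))\rfloor$. By \eqref{e:pattern}, the mean number of successes in these $j$ trials is at least $2n$ when $\Lambda$ is large. By Chebyshev's inequality, fewer than $n$ of them succeed with probability at most $2/n\le1/(2B)$. This proves the claim.

\emph{Step 2: fractional moments.} Put $N_1=bN$, $\gamma=1-1/\log N_1$, $h=\bK(N_1)/10$ and $A_j=\bE[Z_{j,h}^\gamma]$. For $i\ge N_1$, decompose $Z_{i,h}$ according to the last renewal in $[0,i-N_1]$ and the next one. Subadditivity of $x^\gamma$ and independence give
\[
A_i\le\rho\max_{i'<i}A_{i'},\qquad \rho=e^h\sum_{j<N_1}A_j\sum_{t\ge N_1-j}K(t)^\gamma .
\]
If $\rho\le1$, then $(A_i)$ is bounded, and $F(\beta,h)\le0$ by Jensen's inequality.

Since $u(t)\ge K(t)\ge ct^{-2}$, we have $u(j)^\gamma\le Cu(j)$ for $j\le N_1$. For the same reason, $K(t)^\gamma\le CK(t)\max(1,t/N_1)^{\alpha/2}$. Hence the inner sum in $\rho$ is at most $C\fP(\tau_1\ge N_1-j)$. Lemma~\ref{lem:renewal}(4) gives $\bE[Z_{j,h}]\le Cu(j)$, so that $A_j\le Cu(j)$ for $j<N_1$.

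Now let $2N\le j<N_1$. The function $\varphi=\sP(\cA^c\,|\,\tau)$ depends only on $\tau\cap[0,j/2]$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:renewal}(3),(4) give
\[
\bE[Z_{j,h};\cA^c]=u(j)\,\fE_j[e^{hH_j}\varphi]\le Cu(j)B^{-1/2}.
\]
By H\"older's inequality,
\[
A_j\le\bE[Z_{j,h};\cA^c]^\gamma+\bE[Z_{j,h}]^\gamma\,\bP(\cA)^{1-\gamma}\le Cu(j)\big(B^{-1/4}+e^{-B/2}\big).
\]
Finally, $\sum_{j<N_1}u(j)\fP(\tau_1\ge N_1-j)=1$. Therefore
\[
\rho\le CU(2N)\bK(bN/2)+C\big(B^{-1/4}+e^{-B/2}\big).
\]
The first term is at most $Cb^{-\alpha}$ for large $N$. So $\rho\le1$ for suitable $b,B,\Lambda$. Then $h_c(\beta)\ge h\ge\bK(1/P_0)/\Lambda$.
\end{proof}

\section{On the self-energy and disorder irrelevance}\label{sec:irr}

\subsection{Reduction to tight blocks}
Fix $q\in[0,\theta)$ and a horizon $N\le\infty$. Define measures on marks and on links by
\[
\nu(A)=\bE\big[Y\zeta^\theta;\ \log(D\zeta)\in A\big],\qquad
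m=\sum_{1\le t\le N}u(t)v(t)^\theta\,\delta_{-\log v(t)} .
\]
Put $\psi(y)=\min(e^{(1-\theta)y},e^{-qy})$ and $\Psi(x)=\int\psi(x-y)\,m(\dd y)$. Set
\begin{equation}\label{e:Gamma}
\Gamma_k=D^{qk}\int_{\text{tight}}\Psi(x)\,\nu^{\otimes k}(\dd a)\,m^{\otimes(k-1)}(\dd\ell),
\end{equation}
where the integral runs over tight blocks of size $k$ and $x$ is the gain.

\begin{proposition}\label{prop:energy}
For $b\in(1,2]$ there is $\e_0=\e_0(b,D)>0$ with the following property. If $\sum_kb^k\Gamma_k\le\e_0$, then $\sE_n[\mE_n^{\theta-q}]\le3$ for every integer $n\le N$.
\end{proposition}
\begin{proof}
We ignore the sites where $\zeta=0$, and we write $w$ for $w_n$. Call a nonempty set $S$ \emph{dominant} if $w(S)\ge w(J)$ for all nonempty $J\subset S$. Call a set $S$ \emph{light} if $w(J)\le1$ for all $J\subset S$.

Let $\Phi(w)=\min(w,w^{\theta-q})=w^\theta\psi(\log w)$. This function is increasing, concave and subadditive. It satisfies $\Phi(\lambda w)\le\max(\lambda,\lambda^{\theta-q})\Phi(w)$. Put
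\[
I_k=\sup_{n\le N}\sE_n\Big[\sum_{S\subset\tau\cap(0,n)\text{ dominant},\ |S|=k}\Phi(w(S))\Big].
\]

\emph{Step 1: a dominant set splits into tight blocks.} Let $S$ be dominant, with points numbered $1,\dots,k$ and gaps $t_0,\dots,t_k$. Give point $i$ the mark $a_i=\log(D\zeta)$, with $\zeta$ taken at that point. Put $\ell_i=-\log v(t_i)$, and let $i_*$ be the first index maximizing $\ell_i$. For $J\subset S$, each of the $|J|+1$ gaps of $J$ is a union of gaps of $S$. Define
\[
T(J)=\sum_{j\in J}a_j-\sum_{\text{gaps of }J}\max\{\ell_i:\ i\text{ in that gap}\}+\ell_{i_*}.
\]
By \eqref{e:D}, a union of $j$ gaps with total length $t$ satisfies
\begin{equation}\label{e:union}
v(t)\ge D^{-\lceil\log_2j\rceil}\min_iv(t_i)\ge D^{-(j-1)}\min_iv(t_i).
\end{equation}
It follows that $v(n)w(J)\ge D^{-k}e^{T(J)-\ell_{i_*}}$, with equality for $J=S$. So dominance implies $T(S)\ge T(J)$ for every nonempty $J$. With $\Pi_k=D^{\lceil\log_2(k+1)\rceil}$, the bound \eqref{e:union} also gives
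\begin{equation}\label{e:bridge}
w(S)\le\Pi_kD^{-k}e^{T(S)},\qquad \fP_n(S\subset\tau)\le\Pi_k\prod_{i\ne i_*}u(t_i).
\end{equation}
For the second inequality, recall that $u=v$ or $u\equiv1$.

Call a gap $i<i_*$ a \emph{stem} if $\ell_i>\ell_{i'}$ for all $i'<i$. Call a gap $i>i_*$ a stem if $\ell_i>\ell_{i'}$ for all $i'>i$. The stems and the gap $i_*$ cut $S$ into blocks. To each block $\mathcal B$ we attach the stem that borders it on the side away from $i_*$, and we write $y_{\mathcal B}$ for the value of $\ell$ there. This value is at least as large as every link of $\mathcal B$ and every $\ell_i$ further out. Therefore
\[
T(J)=\sum_{\mathcal B:\ J\cap\mathcal B\ne\emptyset}\big(x(J\cap\mathcal B)-y_{\mathcal B}\big).
\]
Since $S$ maximizes $T$, every block is tight. If there are at least two blocks, then any one of them may be removed, so the gains satisfy $x_{\mathcal B}\ge y_{\mathcal B}$. In all cases $\Phi(e^{T(S)})=\prod_{\mathcal B}\Phi(e^{x_{\mathcal B}-y_{\mathcal B}})$. By \eqref{e:bridge},
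\[
\Phi(w(S))\le\Pi_kD^{qk}\prod_{j\in S}\zeta_j^\theta\prod_{i\ne i_*}v(t_i)^\theta\prod_{\mathcal B}\psi(x_{\mathcal B}-y_{\mathcal B}).
\]

Multiply this by the second bound in \eqref{e:bridge}. Integrate the weights against $Y\dd\bP$, and sum over $(t_i)_{i\ne i_*}$, which determine $t_{i_*}$. If there are $j$ blocks, the gap $i_*$ has $j+1$ possible positions among them. Thus
\[
I_k\le\Pi_k^2\sum_{j\ge1}(j+1)\sum_{k_1+\dots+k_j=k}\Gamma_{k_1}\cdots\Gamma_{k_j}.
\]
Put $b_1=\sqrt b$. Since $\Pi_k$ grows polynomially, $b_1^{k+1}\Pi_k^2\le Cb^k$. For small $\e_0$ we obtain
\begin{equation}\label{e:I}
\sum_kb_1^{k+1}I_k\le C\sum_{j\ge1}(j+1)\e_0^j\le b_1-1 .
\end{equation}

\emph{Step 2: light sets.} Given a nonempty set $S$, choose a nonempty subset $J$ of maximal weight. Then $J$ is dominant. Let $t_0,\dots,t_{|J|}$ now denote the gaps of $J$, and let $S_i$ be the part of $S$ strictly inside gap $i$. Computing the weight of $S_i$ relative to its gap, we have
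\[
w(S)=w(J)\prod_iw_{t_i}(S_i).
\]
Each $S_i$ is light, since otherwise adding a subset of $S_i$ would increase $w(J)$. Hence
\begin{equation}\label{e:group}
\mE_n\le1+\sum_{J\text{ dominant}}w(J)\,\mathcal L(J),
\end{equation}
where $\mathcal L(J)$ is the product, over the gaps of $J$, of the total weight of the light subsets of $\tau$ in the gap.

Let $B_n$ be the $\sE_n$-mean of the total weight of the light subsets of $\tau\cap(0,n)$. Given $J\subset\tau$ and the weights on $J$, the gaps are independent with laws $\sP_{t_i}$. So $\mathcal L(J)$ has conditional mean $\prod_iB_{t_i}$. If $S$ itself is light, then $w(J)\le1$ and $w(J)=\Phi(w(J))$. The same grouping therefore gives
\[
B_n\le1+\sum_kI_k\Big(\max_{t<n}B_t\Big)^{k+1}.
\]
Since $B_1=1$, induction and \eqref{e:I} show that $B_n\le b_1$ for all $n\le N$.

\emph{Step 3: conclusion.} Apply $\Phi$ to the sum in \eqref{e:group}. Subadditivity and the conditional Jensen inequality give $\sE_n[\Phi(\mE_n-1)]\le\sum_kb_1^{k+1}I_k\le1$. It remains to note that $\mE_n^{\theta-q}\le2+\Phi(\mE_n-1)$.
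\end{proof}

\subsection{Sufficiency of the moment condition}

\begin{proposition}\label{prop:irr}
Theorem~\ref{thm:polymer}(1) and Theorem~\ref{thm:pinning}(1) hold.
\end{proposition}
\begin{proof}
Take $q=0$ and $N=\infty$. Let $M_*(x)=1+m([0,x])$ for $x\ge0$, and $M_*(x)=1$ for $x<0$. For $x\ge0$ we have $M_*(x)=M(e^x)$ in the pinning model and $M_*(x)\asymp1+x$ for the polymer. In both cases $M_*(2x)\le C_0M_*(x)$ for some $C_0$. Consequently $M_*(x_++j+1)\le C(j+1)^CM_*(x)$, and
\[
\Psi(x)\le\sum_{j\ge0}e^{-(1-\theta)j}M_*(x_++j+1)\le CM_*(x).
\]
Thus $\Gamma_k\le CG_k$, where $G_k$ is defined by \eqref{e:Gamma} with $M_*$ in place of $\Psi$.

Cut a tight block at its first maximal link. By Lemma~\ref{lem:split}, this link lies in $[0,x'\wedge x'']$, and $x\le2(x'\vee x'')$. Integrating $M_*(x)$ over the link gives at most
\[
M_*(x'\wedge x'')\,M_*\big(2(x'\vee x'')\big)\le C_0M_*(x')M_*(x'').
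\]
Hence $G_k\le C_0\sum_{j=1}^{k-1}G_jG_{k-j}$. Comparison with the Catalan numbers gives $G_k\le(4C_0)^{k-1}G_1^k$. By the moment assumption and dominated convergence,
\[
G_1=\bE\big[Y\zeta^\theta M_*(\log(D\zeta))\big]\longrightarrow0\qquad\text{as }\beta\to0 .
\]
So Proposition~\ref{prop:energy} applies with $b=2$ when $\beta$ is small. By Lemma~\ref{lem:energy}, $\bE[W_n^p]\le3$, respectively $\bE[\hat Z_n^p]\le3$, for all $n$.

For the polymer, $W_n$ converges in $L^p$ to a limit of mean one. The weights are positive, so $\{\lim_n W_n>0\}$ is a tail event, and it has probability one. For pinning, Lemma~\ref{lem:loc} with $N=\lceil h^{-1/(\alpha-\e)}\rceil$ gives $F(\beta,h)\ge h^{1/\alpha+o(1)}$. The reverse inequality is the annealed bound $F(\beta,h)\le F(0,h)=h^{1/\alpha+o(1)}$, see \cite[Theorem~2.1]{Gia07}.
\end{proof}

\section{On disorder relevance}\label{sec:rel}

In this section $\beta$ is fixed and \eqref{e:crit} fails.

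\subsection{A pattern that reveals the shift}
The pattern is a chain of sites in which each weight is large enough to pay for the step that leads to it.

\begin{lemma}\label{lem:greedy}
There are $c,C>0$ such that, for every large $k$, there exist an event $G$ determined by the environment up to a time $r\le Ck$, and numbers $P_0\ge e^{-Ck}$ and $P_1$, with
\[
\bP(G)\le P_0,\qquad \sP(G)\ge P_1,\qquad P_1^p\,P_0^{1-p}\ge e^{ck}.
\]
\end{lemma}
\begin{proof}
A \emph{site} at time $n$ is $z=n$ for pinning and $z=(n,x)$ for the polymer. Let $\rho(z)$ be the probability that the path visits $z$. Then
\begin{equation}\label{e:lclt}
\sum_{z\text{ at time }n}\rho(z)^p\ge c\,u(n)v(n)^\theta .
\end{equation}
This is trivial for pinning, and it follows from the local limit theorem for the polymer.

Let $B$ be large. Put $y(n)=B/\min_{1\le j\le n}v(j)$ and $e_n=u(n)\bE[Y;\om\ge y(n)]$. Call a site at time $n$ \emph{high} if $\om\ge y(n)$ there. Condition $\sP$ on a visit to a given site at time $n$. The probability that the path visits a high site before time $n$ is then at most $2D\sum_{j\le n/2}e_j$. This follows from the monotonicity of $y$ and, for pinning, from Lemma~\ref{lem:renewal}(2). Define
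\[
n_0=\sup\Big\{n\ge1:\ 2D\sum_{1\le j\le n/2}e_j\le\tfrac12\Big\},\qquad
\Sigma=\sum_{1\le n\le n_0}u(n)v(n)^\theta\,\bE[Y^p;\om\ge y(n)].
\]

We claim that $\Sigma\ge(\beta B)^\theta/(4D)$. If $n_0<\infty$, then $\sum_{n\le n_0}e_n>1/(4D)$. The claim follows because $Yv(n)\ge\beta B$ at a high site. If $n_0=\infty$, then $\Sigma=\infty$. This is clear when $\bE[\om_+^p]=\infty$. Otherwise, by regular variation, there is an integer $j$ such that $1/v(n')\ge y(n)$ whenever $n'\ge jn$. The terms of \eqref{e:crit} with index in $[jn,j(n+1))$ then sum to at most a constant times the $n$-th term of $\Sigma$. So $\Sigma$ diverges.

A \emph{letter} is a pair $(z,i)$, where $z$ is a site at a time $1\le n\le n_0$ and $i\ge0$ is an integer. Its event is that $z$ is high and $2^i\le Y_z<2^{i+1}$. Let $p_0$ be the $\bP$-probability of this event, and discard the letters with $p_0=0$. Let $p_1$ be the $\sP$-probability that the event holds and that $z$ is the first high site on the path. The choice of $n_0$ gives $p_1\ge\frac12\rho(z)2^ip_0$. By \eqref{e:lclt},
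\[
\sum_{\text{letters}}p_1^p\,p_0^{1-p}\ge c\,4^{-p}\,\Sigma .
\]
Fix $B$ and a finite alphabet of letters on which the left-hand sum is at least $2$.

A word $(z_1,i_1),\dots,(z_k,i_k)$ \emph{appears} if, for each $j$, the event of its $j$-th letter holds in the environment translated by $z_1+\dots+z_{j-1}$. This has $\bP$-probability $\prod p_0$. Under $\sP$, require in addition that each $z_j$ be the first high site of the translated path. These smaller events are disjoint for distinct words. By the Markov property they have probability $\prod p_1$.

Group the words of length $k$ by how often they use each letter. For one group, let $G$ be the event that some word of the group appears, and let $P_0$ and $P_1$ be the sums of $\prod p_0$ and $\prod p_1$ over the group. Then $\bP(G)\le P_0$, $\sP(G)\ge P_1$ and $P_0\ge e^{-Ck}$. Both products are constant on the group, so $P_1^pP_0^{1-p}$ is the sum of $\prod p_1^pp_0^{1-p}$ over the group. These sums add up to at least $2^k$, and there are at most $(k+1)^C$ groups. One group therefore has the required property.
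\end{proof}

\subsection{Necessity of the moment condition}

\begin{proposition}\label{prop:rel-pin}
Theorem~\ref{thm:pinning}(2) holds.
\end{proposition}
\begin{proof}
Take $G$ from Lemma~\ref{lem:greedy}. Since $(p-1)/p=\alpha$, we have $1\ge P_1\ge e^{ck/p}P_0^\alpha$. In particular $P_0\to0$ as $k\to\infty$. Since $P_0\ge e^{-Ck}$ and $U(r)\le Ck$, the right-hand side of \eqref{e:pattern} is at most $P_0^\alpha e^{o(k)}$. So Lemma~\ref{lem:deloc} applies for large $k$.
\end{proof}

\begin{proposition}\label{prop:rel-pol}
Theorem~\ref{thm:polymer}(2) holds.
\end{proposition}
\begin{proof}
We use the coarse-graining of \cite{CV06,Lac10a}. Take $G$ from Lemma~\ref{lem:greedy}, let $B$ be large, and put $N=r\lceil B/P_1\rceil$. Let $\cA$ be the event that $G$ holds after translation by some $(n,x)$ with $0\le n\le N-r$ and $|x|_\infty\le B\sqrt N$. For fixed $B$,
\[
\bP(\cA)\le C_BN^{1+d/2}P_0\le C_B'\,r^{1+d/2}\big(P_1^pP_0^{1-p}\big)^{-d/2}\longrightarrow0\qquad\text{as }k\to\infty .
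\]

Partition $\mathbb Z^d$ into cubes of side $\lceil\sqrt N\rceil$. Start the walk from a law $\mu$ on the cube containing $0$. Under $\sP_\mu$, the translates of $G$ by $(jr,X_{jr})$ for $0\le j<N/r$ are independent, and each has probability at least $P_1$. Together with Doob's inequality for the walk, this gives $\sP_\mu(\cA^c)\le e^{-B}+CB^{-2}$.

For a cube $Q$, let $W(\mu,Q)=\fE_\mu[\prod_{n\le N}Y_{n,X_n};X_N\in Q]$. By \eqref{e:shift} and the Cauchy--Schwarz inequality,
\[
\bE\big[W(\mu,Q)^{1/2}\big]\le\min\Big\{\bP(\cA)^{1/2}+\sP_\mu(\cA^c)^{1/2},\ \fP_\mu(X_N\in Q)^{1/2}\Big\}.
\]
The second bound has Gaussian decay in the index of $Q$, uniformly in $N$ and $\mu$. The first is arbitrarily small if we take $B$ and then $k$ large. We can thus arrange that $\sum_Q\bE[W(\mu,Q)^{1/2}]\le\frac12$ for all such $\mu$.

Decompose $W_{jN}$ according to the cubes visited at times $N,2N,\dots,jN$. Subadditivity of the square root and successive conditioning give $\bE[W_{jN}^{1/2}]\le2^{-j}$. Since $\bE[W_n^{1/2}]$ is nonincreasing in $n$, it decays exponentially. The Borel--Cantelli lemma concludes the proof.
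\end{proof}

\section{On the critical point shift in the marginal case}\label{sec:shift}

We work under the assumptions of Theorem~\ref{thm:shift}, so that $u(n)\sim c_un^{-1/p}$. Put
\begin{equation}\label{e:R}
\lambda=pc_\om\beta^p,\qquad \kappa=pc_u^p,\qquad
R=\frac\pi{\sqrt{2\kappa\lambda}}=\frac{\pi\,\beta^{-p/2}}{p\sqrt{2c_\om c_u^p}} .
\end{equation}
We must show that $\log h_c(\beta)\sim-\alpha pR$.

Fix $\Delta>0$ and $a_0\in\mathbb R$. Integration by parts and the asymptotics of $u$ give
\begin{equation}\label{e:cells}
\bE\big[\zeta^p;\ \log\zeta\in[a,a+\Delta)\big]\sim\lambda\Delta,\qquad
\sum_{t:\ -\log u(t)\in[\ell,\ell+\Delta)}u(t)^p\longrightarrow\kappa\Delta .
\end{equation}
The first relation holds as $\beta\to0$, uniformly in $a\ge a_0$. The second holds as $\ell\to\infty$. Marks and links are thus nearly Lebesgue distributed, and $R$ is the value of $s$ at which \eqref{e:DR} blows up when $2\mu^2=\kappa\lambda$.

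\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
We have $\limsup_{\beta\downarrow0}R^{-1}\log h_c(\beta)\le-\alpha p$.
\end{proposition}
\begin{proof}
Fix a small $\e>0$, and put $s=(1-\e)R$ and $b=\sqrt{1+\e}$. Let $N$ be the largest integer such that $u(t)\ge e^{-s}$ for all $t\le N$. Then $\log N=ps+O(1)$. We check the hypothesis of Proposition~\ref{prop:energy} with this horizon.

Divide $[0,\infty)$ into cells of length $\Delta$. We can fix $\Delta$ so large that, for small $\beta$, every cell has $\nu$-mass at most $b\lambda\Delta$ and $m$-mass at most $b\kappa\Delta$. For $\nu$, use \eqref{e:cells}, the identity $Y\zeta^\theta=\zeta^p+\zeta^\theta$ and the bound $\bE[\zeta^\theta;D\zeta\ge1]\le C\beta^p$. For $m$, use \eqref{e:cells} with unit cells. Now fix $q\in(0,\theta)$ with $D^qe^{4q\Delta}\le b$. The constants below do not depend on $\beta$.

The measure $m$ is carried by $[0,s]$ and has bounded mass on unit intervals. Hence $\Psi(x)\le Ce^{-q(x-s)_+}$. By Lemma~\ref{lem:split}(1), a tight block with a negative mark has size one. Such blocks contribute at most $C\nu((-\infty,0))\le C\beta^\theta$ to $\Gamma_1$.

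In every other tight block, replace each link by a uniform point of its own cell. Replace each mark by a uniform point of the cell two places above its own. The new block is tight, by Lemma~\ref{lem:split}(2) with $t=\Delta$ and $t'=0$. Its links are at most $s'=s+\Delta$, and its gain has increased by at most $4k\Delta$. The image of $\nu^{\otimes k}\otimes m^{\otimes(k-1)}$ is at most $(b\lambda)^k(b\kappa)^{k-1}$ times Lebesgue measure. Define $\mu$ by $2\mu^2=b^4\kappa\lambda$, so that $\mu=(1+\e)\pi/(2R)$. Lemma~\ref{lem:DR} gives
\[
\sum_kb^k\Gamma_k\le C\beta^\theta+C\lambda\left(\int_0^{s'}\frac{\dd x}{\cos^2(\mu x)}+\int_{s'}^\infty\frac{e^{-(q-2\mu\tan(\mu s'))(x-s')}}{\cos^2(\mu s')}\,\dd x\right).
\]
As $\beta\to0$, we have $\mu\to0$ and $\mu s'\to(1-\e^2)\pi/2$. The right-hand side is therefore at most $C\beta^\theta+C\lambda R$, which tends to $0$.

Proposition~\ref{prop:energy} and Lemma~\ref{lem:energy} give $\bE[\hat Z_N^{p-q}]\le3$ for small $\beta$. By Lemma~\ref{lem:loc}, $h_c(\beta)\le N^{-\alpha+\e}$. Letting $\e\to0$ finishes the proof.
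\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{prop:lower}
We have $\liminf_{\beta\downarrow0}R^{-1}\log h_c(\beta)\ge-\alpha p$.
\end{proposition}
\begin{proof}
Fix $\e>0$ and let $\beta$ be small. Put
\[
s=(1+\e)R,\qquad k=\lceil(\log R)^2\rceil,\qquad \delta=\lceil\sqrt R\,\rceil .
\]

\emph{Step 1: the pattern.} By Lemma~\ref{lem:DR}, the tight blocks $(a^\circ,\ell^\circ)$ of size $k$ with gain in $[s,s+1]$ have volume at least $(2s^2/\pi^2)^{k-1}$. Let $\mathcal V$ be the set of integer blocks obtained from them by
\[
a_i=\lceil a_i^\circ\rceil+2\delta,\qquad \ell_i=\lfloor\ell^\circ_i\rfloor+\delta .
\]
Then $(2s^2/\pi^2)^{k-1}\le|\mathcal V|\le(2s)^{2k}$. By Lemma~\ref{lem:split}, every block of $\mathcal V$ satisfies
\begin{equation}\label{e:margin}
x=s+(k+1)\delta+O(k),\qquad \delta\le\ell_i\le x-k\delta,\qquad x-x(J)\ge\delta\ \text{ for }0<|J|<k .
\end{equation}

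A \emph{cluster} is a set of sites $n_1<\dots<n_k$, together with its weights, whose \emph{type}
\[
a_i=\lfloor\log\zeta_{n_i}\rfloor,\qquad \ell_i=\lfloor-\log u(n_{i+1}-n_i)\rfloor
\]
belongs to $\mathcal V$. Its \emph{value} is $V=\prod_i\zeta_{n_i}\prod_iu(n_{i+1}-n_i)=e^{x+O(k)}$. By \eqref{e:cells}, the $\bP$-mean of the sum of $V^p$ over the clusters with $n_1=1$ is at least
\[
(2s^2/\pi^2)^{k-1}\lambda^k\kappa^{k-1}e^{-o(k)}=(1+\e)^{2k}e^{-o(k)}.
\]
Here we used $2s^2\kappa\lambda/\pi^2=(1+\e)^2$ and $\log(1/\lambda)=O(\log R)=o(k)$.

By \eqref{e:margin}, $\log V$ ranges over an interval of length $O(k)$. We choose $V_0$ so that the clusters with $V_0\le V<eV_0$ carry a fraction at least $c/k$ of this mean. From now on we keep only these clusters. Let $P_0$ be the $\bP$-mean number of them with $n_1=1$. Then
\begin{equation}\label{e:mass}
P_0V_0^p\ge(1+\e)^k,\qquad \log V_0=(1+o(1))s .
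\end{equation}
Let $G$ be the event that there is a cluster with $n_1=1$, so that $\bP(G)\le P_0$. Put $r=\lceil(V_0e^{-\delta})^p\rceil$. By \eqref{e:margin}, every cluster has $n_k-n_1\le Cke^{p(x-k\delta)}<r$. Hence $G$ is determined by $\om_1,\dots,\om_r$.

\emph{Step 2: the pattern under $\sP$.} Let $\mathcal N$ be the number of clusters contained in $\tau$ with $1\le n_1\le r$. Since $Y\ge\zeta$, we have $\sE[\mathcal N]\ge U(r)V_0P_0$. We claim that $\sE[\mathcal N^2]\le2\sE[\mathcal N]$.

Condition on the event that a given set $S$ is one of these clusters. We bound the mean number of other clusters $S'$ counted by $\mathcal N$. Fix the type $(a,\ell)$ of $S'$, the set $S\cap S'$, and the set $J$ of positions that $S\cap S'$ occupies in $S'$. There are at most $4^k(2s)^{2k}$ choices, and $|J|<k$.

Suppose first that $J\neq\emptyset$. Every point of $S'\setminus S$ is joined to $S\cap S'$ by free links, in the sense of \eqref{e:free}. So we can place these points one at a time, using each free link once. The point placed through $\ell_i$ lies within distance $Ce^{p\ell_i}$ of a point already placed.

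Let $A$ consist of $0$, $S$ and the points already placed. By Lemma~\ref{lem:renewal}(2), for $n\notin A$,
\[
\fP(n\in\tau\,|\,A\subset\tau)\le D\sum_{j\in A}u(|n-j|).
\]
The sum of this over an interval of length $t\ge1$ is at most $Ckt^\alpha$. Since $\alpha p=\theta$, the placement through $\ell_i$ contributes a factor at most $Cke^{\theta\ell_i}$. The weights at the new points are independent and size-biased. Each has the required mark $a_i$ with probability at most $Ce^{-\theta a_i}$. By \eqref{e:free} and \eqref{e:margin}, the mean number of such $S'$ is at most
\[
(Ck)^ke^{-\theta(x-x(J))}\le(Ck)^ke^{-\theta\delta}.
\]

If $J=\emptyset$, we place the first point in $[1,r]$ and then use all the links. This gives the bound $(Ck)^kr^\alpha e^{-\theta x}\le(C'k)^ke^{-\theta\delta}$. The sum over all choices is at most $\exp\{C(\log R)^3-\theta\sqrt R\}\le1$, which proves the claim. By the Cauchy--Schwarz inequality,
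\begin{equation}\label{e:success}
\sP(G\text{ occurs at some }0\le i<r)\ge\sP(\mathcal N\ge1)\ge\tfrac12U(r)V_0P_0 .
\end{equation}

\emph{Step 3: conclusion.} By \eqref{e:success}, $P_0\le C/V_0\to0$. By \eqref{e:mass}, $\log(1/P_0)=O(R)$, whereas
\[
V_0P_0^{1-\alpha}=(P_0V_0^p)^{1/p}\ge(1+\e)^{k/p}
\]
grows faster than any power of $R$. Since $\bK(1/P_0)\asymp P_0^\alpha$, condition \eqref{e:pattern} holds for small $\beta$. Lemma~\ref{lem:deloc} gives
\[
h_c(\beta)\ge cP_0^\alpha\ge cV_0^{-\alpha p}=\exp\{-\alpha p(1+\e+o(1))R\}.
\]
Letting $\e\to0$ finishes the proof.
\end{proof}

\appendix
\section{Miscellaneous results}\label{sec:app}

The following renewal estimates are standard.

\begin{lemma}\label{lem:renewal}
Assume \eqref{e:K}.
\begin{enumerate}
\item We have $u(n)\sim\frac{\alpha\sin(\pi\alpha)}{\pi}\frac{n^{\alpha-1}}{L(n)}$ and $\bK(n)\sim\frac{L(n)}{\alpha n^{\alpha}}$. Moreover, $U(n)\sim nu(n)/\alpha$ and $\fE[\tau_1\wedge n]\le Cn\bK(n)$.
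\item For $0<j<n$, $\fP_n(j\in\tau)\le Du(\min(j,n-j))$.
\item If $f\ge0$ depends only on $\tau\cap[0,n/2]$, then $\fE_n[f]\le C\fE[f]$.
\item If $j\le n$ and $0\le h\le\bK(n)/10$, then $\fE_j[e^{2hH_j}]\le C$. Also, $\fP_n(H_n<n^{\alpha-\e})\to0$ for every $\e\in(0,\alpha)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The first relation is Doney's renewal theorem \cite[Theorem~B]{Don97}. The others follow from Karamata's theorem.

(2) Apply \eqref{e:D} to the identity $\fP_n(j\in\tau)=u(j)u(n-j)/u(n)$.

(3) Put $n'=\lfloor n/2\rfloor$. Given $\tau\cap[0,n']$ with last point $i$, the probability that $n\in\tau$ is
\[
\bK(n'-i)^{-1}\sum_{n'<t\le n}K(t-i)u(n-t).
\]
The terms with $t\le3n/4$ contribute at most $Cu(n)$. The remaining terms contribute at most $CK(n)\,nu(n)/\bK(n)\le Cu(n)$.

(4) We have $\fP(H_n\ge i)\le(1-\bK(n))^i$, and so $\fE[e^{4hH_n}]\le C$. Split $[0,j]$ into two halves. The first bound then follows from the Cauchy--Schwarz inequality, time reversal and (3). For the second, (3) and Markov's inequality give $\fP_n(H_n<i)\le C\fP(\tau_i>n/2)\le Ci\bK(n)$.
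\end{proof}

\end{document}
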